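\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\opt}{\mathrm{opt}^{(h)}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\con}{\mathsf{congestion}}
\newcommand{\dil}{\mathsf{dilation}}
\DeclareMathOperator{\flow}{flow}
\DeclareMathOperator{\link}{link}

\title{Hop-Constrained Oblivious Routing Without Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the hop-constrained oblivious routing
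theorem of Ghaffari, Haeupler, and Zuzic [STOC 2021], with better bounds.

For every undirected $n$-node network and every hop bound $h$, we construct an
oblivious routing whose paths have $h\cdot O(\log^2 n)$ hops and whose
congestion, on every demand, is within a factor $O(\log n)$ of the best
congestion of $h$-hop paths. The two factors were $O(\log^7 n)$ and
$O(\log^2 n\cdot\log^2(h\log n))$ in the original theorem, and were recently
lowered to $\tilde O(\log^5 n)$ and $\tilde O(\log^2 n)$ by Filtser and Zuzic.
Our congestion factor matches R\"acke's optimal bound for routing without hop
constraints.

The proof uses no tree embedding and no graph decomposition. A packet visits
random intermediate nodes, one per distance scale, each drawn with probability
proportional to $\exp(-\text{distance})$. The analysis needs only the triangle
inequality, Jensen's inequality, and a separating hyperplane.
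\end{abstract}

\section{Introduction and Related Work}

A packet can be delayed because its route is long or because its route is
crowded. Hop-constrained oblivious routing addresses both causes in the
following situation.

\begin{center}
\begin{minipage}{0.85\textwidth}
\emph{We know an undirected network with edge capacities and a number $h$, but
not the traffic. Every packet must pick a random route from its two endpoints
alone. Routes should not be much longer than $h$ hops, and whatever traffic
arrives, the congestion should be close to the best that $h$-hop routes could
achieve for it.}
\end{minipage}
\end{center}

Ghaffari, Haeupler, and Zuzic~\cite{GHZ21} proved that this is possible with
polylogarithmic losses in every network. This paper gives an elementary proof of
their theorem, which also brings the loss in congestion down to $O(\log n)$.

\subsection{Background on routing}

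\paragraph{Congestion and dilation:}
For a collection of paths in a unit-capacity network, $\con$ is the largest load
of an edge and $\dil$ is the largest number of hops of a path. By the theorem of
Leighton, Maggs, and Rao~\cite{LMR94}, the time needed to move packets along
these paths is $\Theta(\con+\dil)$. Fast delivery therefore comes down to
choosing paths that keep both quantities small.

\paragraph{The hop bound:}
The best balance between the two depends on the traffic, which an oblivious
scheme does not see. Following~\cite{GHZ21}, we give the scheme a target $h$ for
the dilation. Its \emph{hop stretch} is the factor by which its paths may exceed
$h$ hops. Its \emph{congestion approximation} is its worst-case ratio to the
best $h$-hop routing.

\subsection{Prior work on oblivious routing}

\paragraph{Congestion alone:}
Valiant and Brebner~\cite{VB81} introduced routing through a random intermediate
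node on the hypercube. R\"acke obtained a polylogarithmic ratio on all
undirected graphs~\cite{Rac02}, and later the ratio $O(\log n)$~\cite{Rac08} by
a duality reduction to the tree embeddings of Fakcharoenphol, Rao, and
Talwar~\cite{FRT04}. The ratio $\Omega(\log n)$ is unavoidable already on
grids~\cite{BL99,MMVW97}.

\paragraph{Hop constraints:}
The main theorem of~\cite{GHZ21} gives hop stretch $O(\log^7 n)$ and congestion
approximation $O(\log^2 n\cdot\log^2(h\log n))$. Its proof starts from the
embeddings of Haeupler, Hershkowitz, and Zuzic~\cite{HHZ21} into \emph{partial}
trees, which omit some nodes. Duality turns these into a routing that fails with
constant probability, in a way that depends on the demand. A second family of
partial trees makes the failures rare, and a last step removes them. Filtser
improved the embeddings~\cite{Fil21}. Recently, Filtser and Zuzic~\cite{FZ26}
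improved them further and, within the same framework, obtained hop stretch
$\tilde O(\log^5 n)$ and congestion approximation $\tilde O(\log^2 n)$. These
are the best previous bounds we know of. A different approach, through
hop-constrained expander decompositions, gives efficiently constructible
routings with subpolynomial losses~\cite{HRG22}.

\paragraph{Routing for total length:}
Our construction is closest to the $\ell_1$-oblivious routing of Rozho\v{n},
Grunau, Haeupler, Zuzic, and Li~\cite{RGHZL22}, which spreads each node over
cluster centers at every scale and sends flow between centers of consecutive
scales. Kyng, Probst Gutenberg, and Rieder~\cite{KPR25} obtained the ratio
$O(\log n)$ for a version of it based on exponential random
shifts~\cite{MPX13}. They show that the expected distances from a node to its
centers, each divided by its scale, sum to $O(\log n)$; see also~\cite{CD21}.
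These routings have no hop constraint.

\subsection{Our contribution}

\begin{theorem}[Informal]
Every undirected network has, for every $h\ge1$, an oblivious routing on paths
of $h\cdot O(\log^2 n)$ hops whose congestion is within a factor $O(\log n)$ of
the optimum over $h$-hop paths.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. It implies the main theorem
of~\cite{GHZ21}. For $h=n$ it recovers R\"acke's $O(\log n)$ ratio, so the
congestion bound is the best possible one that holds for all $h$. We do not know
whether the hop stretch is optimal, and our routing lacks the tree structure
that some applications of~\cite{GHZ21,FZ26} use.

Several ingredients are borrowed. The passage from congestion to edge lengths
follows~\cite{Rac08}. Metrics that mix length with hop count come
from~\cite{HHZ21}, and chains of centers from~\cite{RGHZL22}. The distribution
of our intermediate nodes is the exponential mechanism of McSherry and
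Talwar~\cite{MT07} on a metric space (as in~\cite{DHPRZ12}), and
Lemma~\ref{lem:smooth} is essentially its privacy guarantee.
Lemma~\ref{lem:telescope} is an analogue of the telescoping bounds
of~\cite{FRT04,KPR25}. What we add is the charging argument of
Section~\ref{sec:charging}. It combines these ingredients so that no node is
ever omitted and no route ever fails.

\section{Preliminaries}

\paragraph{Graphs:}
Let $G=(V,E,c)$ be an undirected graph with $n\ge2$ nodes and capacities
$c_e>0$. The capacities are \textbf{polynomially bounded} if they lie in $[1/L,L]$
with $L=\poly(n)$. We merge parallel edges by adding their capacities. We assume
that $G$ is connected; otherwise the proof applies to each component, with $n$
as an upper bound on its size.

\paragraph{Paths and flows:}
Paths may repeat nodes, and an \textbf{$h$-hop path} has at most $h$ edges. A
\textbf{flow} is a vector in $\R_{\ge0}^E$, and flows are compared coordinate by
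coordinate. For a path $P$, the flow $\flow(P)$ counts how often $P$ uses each
edge. For vectors $\ell,f\in\R^E$ we write $\ell(f)=\sum_e\ell_ef_e$, and we
call $\ell(P)=\ell(\flow(P))$ the \textbf{length} of $P$.

\paragraph{Routings:}
Fix $h\ge1$. A pair $(s,t)$ of distinct nodes is \textbf{admissible} if an
$h$-hop path joins them. A \textbf{routing scheme} $R$ gives each admissible
pair a distribution $R_{s,t}$ over $s$--$t$ paths, and a \textbf{demand} $\calD$
gives it a number $\calD_{s,t}\ge0$. Put
\[
  \flow(R_{s,t})=\E_{P\sim R_{s,t}}[\flow(P)],\qquad
  \flow(\calD,R)=\sum_{s,t}\calD_{s,t}\flow(R_{s,t}).
\]
The \textbf{congestion} of $R$ on $\calD$ is $\max_e\flow(\calD,R)_e/c_e$. Its
minimum over schemes that use only $h$-hop paths is denoted by $\opt(\calD)$.

\begin{definition}[\cite{GHZ21}]
A scheme $R$ is an \textbf{$h$-hop oblivious routing} with \textbf{hop stretch}
$\beta$ and \textbf{congestion approximation} $\alpha$ if it uses only
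$\beta h$-hop paths and
$\flow(\calD,R)\le\alpha\cdot\opt(\calD)\cdot c$ for every demand $\calD$.
\end{definition}

Restricting to admissible pairs loses nothing. Positive demand between any other
two distinct nodes makes the optimum infinite, so such a pair may simply use a
path with the fewest hops.

\section{Hop-Constrained Oblivious Routing: A Technical Overview}

\begin{theorem}\label{thm:main}
Let $G$ have polynomially bounded capacities and let $h\ge1$. Then $G$ has an
$h$-hop oblivious routing with hop stretch $O(\log^2 n)$ and congestion
approximation $O(\log n)$.
\end{theorem}

\noindent\textbf{Remark.}
The version for individual packets follows in the usual way. Suppose that some
requests in a unit-capacity multigraph with $\poly(n)$ edges can be routed on
$h$-hop paths with congestion $C^*\ge1$. Sample their paths independently,
remove cycles, and choose uniformly among parallel edges. Each edge load is then
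a sum of independent $\{0,1\}$-variables with mean $O(C^*\log n)$. By Chernoff
and union bounds, the maximum load is $O(C^*\log n)$, both with high probability
and in expectation.

\medskip
This section states the main lemma and describes the routing.
Section~\ref{sec:analysis} proves the lemma and the theorem.
Section~\ref{sec:computation} computes the routing in polynomial time, and
Appendix~\ref{app:capacities} removes the assumption on the capacities.

\subsection{Certificates of competitiveness}

To compare a scheme with all $h$-hop routings at once, we give each edge a
budget of flow. The budgets along any competing path must pay for our route
between its endpoints.

\begin{definition}
A \textbf{certificate} for a scheme $R$ is a family of flows $(M_e)_{e\in E}$
such that, for every admissible pair $(s,t)$ and every simple $h$-hop $s$--$t$
path $P$,
\begin{equation}\label{eq:certificate}
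  \flow(R_{s,t})\le\sum_{e\in P}M_e .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:certificate}
If $R$ has a certificate with $\sum_ec_eM_e\le\alpha c$, then $R$ has congestion
approximation $\alpha$.
\end{lemma}

\begin{proof}
Let $R^*$ be an optimal $h$-hop scheme for a demand $\calD$; we may take its
paths to be simple. Average \eqref{eq:certificate} over $P\sim R^*_{s,t}$,
multiply by $\calD_{s,t}$, and sum over the pairs. This gives
\[
  \flow(\calD,R)\le\sum_e\flow(\calD,R^*)_e\,M_e
  \le\opt(\calD)\sum_ec_eM_e\le\alpha\cdot\opt(\calD)\cdot c. \qedhere
\]
\end{proof}

By duality (Section~\ref{sec:together}), it will be enough to find a certificate
that is cheap for one given length function.

\begin{lemma}[Main lemma]\label{lem:main}
For all edge lengths $\ell\colon E\to[n,\Lambda]$ there is a routing scheme on
paths of $h\cdot O(\log n\cdot\log\Lambda)$ hops that has a certificate with
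$\ell(M_e)\le O(\log n)\cdot\ell_e$ for every edge $e$.
\end{lemma}

\subsection{An overview of the routing}\label{sec:routing}

Fix lengths $\ell\colon E\to[n,\Lambda]$. The scheme of Lemma~\ref{lem:main} is
built from hubs and links.

\paragraph{Hubs:}
For each integer \textbf{level} $j\ge0$, let $d_j$ be the shortest-path metric
in which edge $e$ has weight $2^{-j}\ell_e+1/h$. For nodes $v,u$ define
\[
  p_j^v(u)=\frac{\exp(-d_j(v,u))}{Z_j(v)},\qquad
  Z_j(v)=\sum_{u\in V}\exp(-d_j(v,u)).
\]
The term $u=v$ equals $1$, so $1\le Z_j(v)\le n$. A \textbf{level-$j$ hub of
$v$} is a random node $u$ drawn from $p_j^v$ conditioned on $d_j(v,u)\le\ln n$.
Since all lengths are at least $n>\ln n$, the level-$0$ hub of $v$ is always
$v$.

\paragraph{Links:}
Let $H=2h(\ln n+5)$. For nodes $a,b$ joined by an $H$-hop path, fix
$\link(a,b)$ to be such a path from $a$ to $b$ of minimum length.

\medskip
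A packet climbs from $s$ through hubs of increasing level and then descends to
$t$. It turns around at the level that matches the $h$-hop distance between $s$
and $t$.

\begin{algorithm}[H]
\caption{Sampling from $R_{s,t}$ for an admissible pair $(s,t)$ and lengths $\ell$.}
\label{alg:route}
\begin{algorithmic}[1]
\STATE Let $\lambda$ be the minimum length of an $h$-hop $s$--$t$ path, and let
  $k=\lfloor\log_2\lambda\rfloor\ge1$.
\STATE Independently draw a level-$j$ hub $a_j$ of $s$ for $0\le j\le k$, and a
  level-$j$ hub $b_j$ of $t$ for $0\le j<k$. Set $b_k=a_k$.
\STATE Follow $\link(a_{j-1},a_j)$ for $j=1,\dots,k$. Then follow
  $\link(b_{j-1},b_j)$ backwards for $j=k,\dots,1$.
\end{algorithmic}
\end{algorithm}

The idea of the analysis is as follows. Every competing $h$-hop path has length
at least $2^k$. So for each $j\le k$ it spends length $2^j$ on edges that start
within $d_j$-distance $2$ of $s$, and likewise near $t$. Nodes this close have
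the same hub distribution up to a constant factor. Those edges can therefore pay
for the level-$j$ link, in proportion to their lengths, out of budgets that do
not depend on $s$ and $t$.

In a tree embedding, an edge instead pays whenever a cluster boundary separates
its endpoints. The term $1/h$ in $d_j$ can make this happen too often for a very
short edge, which is why the earlier proofs discard nodes near boundaries. Here
an edge is charged only in proportion to $2^{-j}\ell_e$.

\section{Analysis of the Routing}\label{sec:analysis}

Until Section~\ref{sec:together}, the lengths $\ell$ remain fixed. Let
$Q_j(x,u)$ be a $d_j$-shortest path from $x$ to $u$, and put
\[
  B_j(x)=\{u: d_j(x,u)\le\ln n+5\},\qquad
  r_j(x)=\sum_{u\in V}p_j^x(u)\,\ell(Q_j(x,u)),\qquad
  \kappa=2\exp(10).
\]

\subsection{Two properties of hubs}

\begin{lemma}[Nearby nodes have similar hubs]\label{lem:smooth}
Let $a$ be a level-$j$ hub of $v$, and let $d_j(v,x)\le5$. Then $a\in B_j(x)$
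always, and $\Pr[a=u]\le\kappa\,p_j^x(u)$ for every node $u$.
\end{lemma}

\begin{proof}
The first claim is the triangle inequality. The nodes $u$ with $d_j(v,u)>\ln n$
contribute less than $1$ to $Z_j(v)$, while $v$ contributes $1$. So the
conditioning event has probability at least $1/2$, and $\Pr[a=u]\le2p_j^v(u)$.
Replacing $v$ by $x$ changes every distance by at most $5$. It therefore changes
the numerator and the denominator of $p_j^v(u)$ by a factor of at most $\exp(5)$
each.
\end{proof}

\begin{lemma}[Hubs are close on average]\label{lem:telescope}
Every node $x$ satisfies $\sum_{j\ge0}2^{-j}r_j(x)\le2\ln n$.
\end{lemma}

\begin{proof}
Measuring the path $Q_j(x,u)$ at level $j+1$ shows that
$d_{j+1}(x,u)\le d_j(x,u)-2^{-j-1}\ell(Q_j(x,u))$. With Jensen's inequality,
\[
  \frac{Z_{j+1}(x)}{Z_j(x)}
  \ge\sum_up_j^x(u)\exp\bigl(2^{-j-1}\ell(Q_j(x,u))\bigr)
  \ge\exp\bigl(2^{-j-1}r_j(x)\bigr).
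\]
Take logarithms and sum over $j$. The left side telescopes to at most $\ln n$,
because $1\le Z_j(x)\le n$.
\end{proof}

\subsection{Charging links to a competing path}\label{sec:charging}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $R$ be the scheme of Algorithm~\ref{alg:route}.

\medskip\noindent\textbf{The budgets.}
Let $x\in V$, $j\ge1$, $a\in B_{j-1}(x)$, and $b\in B_j(x)$. Every edge has
weight at least $1/h$ at every level, so $Q_{j-1}(x,a)$ and $Q_j(x,b)$ have at
most $H/2$ hops each. Joining them at $x$ shows that $\link(a,b)$ exists and
that
\begin{equation}\label{eq:link}
  \ell(\link(a,b))\le\ell(Q_{j-1}(x,a))+\ell(Q_j(x,b)).
\end{equation}
For each node $x$ and each edge $e=\{x,y\}$, define the flows
\begin{align*}
  F_j(x)&=\sum_{a\in B_{j-1}(x)}\ \sum_{b\in B_j(x)}
          p_{j-1}^x(a)\,p_j^x(b)\,\flow(\link(a,b)),\\
  M_e&=2\kappa^2\,\ell_e\sum_{j\ge1}2^{-j}\bigl(F_j(x)+F_j(y)\bigr).
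\end{align*}
By \eqref{eq:link} we have $\ell(F_j(x))\le r_{j-1}(x)+r_j(x)$.
Lemma~\ref{lem:telescope} then gives
$\sum_{j\ge1}2^{-j}\ell(F_j(x))\le3\ln n$, and hence
$\ell(M_e)\le12\kappa^2\ln n\cdot\ell_e$.

\medskip\noindent\textbf{One link.}
Fix an admissible pair $(s,t)$ with top level $k$. Since $\lambda<2^{k+1}$, we
have $d_k(s,t)\le3$. Fix a side $v\in\{s,t\}$ and a level $1\le j\le k$. Let
$(a,b)$ be $(a_{j-1},a_j)$ if $v=s$, and $(b_{j-1},b_j)$ if $v=t$. Then $a$ is a
level-$(j-1)$ hub of $v$, and $b$ is an independent level-$j$ hub of a node
$v'$. Here $v'=v$, except that $v'=s$ when $v=t$ and $j=k$. In both cases
$d_j(v',v)\le3$.

Call a node $x$ \emph{close} if an $h$-hop path of length less than $2^j$ joins
it to $v$. A close node has $d_{j-1}(v,x)\le3$ and $d_j(v',x)\le3+2=5$, so
Lemma~\ref{lem:smooth} applies to both $a$ and $b$. Thus $a\in B_{j-1}(x)$ and
$b\in B_j(x)$, and by independence
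\begin{equation}\label{eq:close}
  \E[\flow(\link(a,b))]\le\kappa^2F_j(x)\qquad\text{for every close node }x.
\end{equation}

\medskip\noindent\textbf{Hop count.}
The node $v$ itself is close, so every link that the algorithm asks for exists.
A route consists of $2k$ links of at most $H$ hops each, and
$k\le\log_2(n\Lambda)$. It therefore has $h\cdot O(\log n\cdot\log\Lambda)$
hops.

\medskip\noindent\textbf{The budgets form a certificate.}
Let $P$ be a simple $h$-hop $s$--$t$ path, so that $\ell(P)\ge2^k\ge2^j$. Walk
along $P$ from $v$ until the length covered first reaches or exceeds $2^j$, and
let $P'$ be the set of edges traversed. Each $e\in P'$ is entered at a close
node $x_e$. Average \eqref{eq:close} over these nodes with weights
$\ell_e/\ell(P')$, which sum to $1$ and are at most $2^{-j}\ell_e$:
\[
  \E[\flow(\link(a,b))]
  \le\kappa^2\sum_{e\in P'}2^{-j}\ell_e\,F_j(x_e)
  \le\kappa^2\sum_{e=\{x,y\}\in P}2^{-j}\ell_e\bigl(F_j(x)+F_j(y)\bigr).
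\]
Summing over the two sides $v$ and the levels $j\le k$ gives
$\flow(R_{s,t})\le\sum_{e\in P}M_e$.
\end{proof}

\subsection{Putting it together: from lengths to congestion}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C=\sum_ec_e$ and $\Lambda=n(1+C/\min_ec_e)=\poly(n)$. For this $\Lambda$,
Lemma~\ref{lem:main} gives a hop bound $\beta h$ with $\beta=O(\log^2 n)$ and a
bound $\ell(M_e)\le\gamma\ell_e$ with $\gamma=O(\log n)$. Neither $\beta$ nor
$\gamma$ depends on $\ell$.

Let $\calY$ be the set of vectors $y\in\R^E$ such that some scheme on
$\beta h$-hop paths has a certificate with $\sum_ec_eM_e\le y$. This set is
nonempty by Lemma~\ref{lem:main}, and it is closed under increasing coordinates.
It is convex, because a mixture of schemes is certified by the same mixture of
their certificates. By Lemma~\ref{lem:certificate}, it suffices to show that
$3\gamma c\in\calY$.

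Suppose not. A hyperplane then separates $3\gamma c$ from $\calY$: there is a
vector $w\ne0$ with $w(y)\ge3\gamma\,w(c)$ for all $y\in\calY$. Since $\calY$ is
closed under increasing coordinates, $w\ge0$. Scale $w$ so that $w(c)=1$, and
set $\ell_e=n(1+Cw_e)$. As $w_e\le1/c_e$, these lengths lie in $[n,\Lambda]$,
and $\ell(c)=2nC$. Apply Lemma~\ref{lem:main} to $\ell$ and let
$y=\sum_ec_eM_e\in\calY$. Then
\[
  nC\cdot w(y)\le\ell(y)=\sum_ec_e\,\ell(M_e)\le\gamma\,\ell(c)=2\gamma\,nC .
\]
So $w(y)\le2\gamma$, which contradicts $w(y)\ge3\gamma$.
\end{proof}

\section{Computational Aspects}\label{sec:computation}

For rational capacities, a routing with the guarantees of Theorem~\ref{thm:main}
can be found in polynomial time by linear programming, in the spirit of Azar,
Cohen, Fiat, Kaplan, and R\"acke~\cite{ACFKR04}.

Let $N=\min\{\lfloor\beta h\rfloor,n-1\}$. Form the layered graph on
$V\times\{0,\dots,N\}$ with an arc from $(u,i)$ to $(v,i+1)$ whenever $u=v$ or
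$\{u,v\}\in E$. A unit flow from $(s,0)$ to $(t,N)$ describes a distribution
$R_{s,t}$ over $N$-hop paths, and $\flow(R_{s,t})$ is a linear function of it.
Take as variables one such unit flow per admissible pair, the flows $M_e$, and a
number $\alpha$. Minimize $\alpha$ subject to \eqref{eq:certificate} and
$\sum_ec_eM_e\le\alpha c$. The proof of Theorem~\ref{thm:main} shows that the
optimum is $O(\log n)$, since removing cycles from paths preserves a
certificate.

There are polynomially many variables, and only the constraints
\eqref{eq:certificate} are too numerous to list. For a pair $(s,t)$ and a
coordinate $g\in E$, they say that $\flow(R_{s,t})_g$ is at most the $h$-hop
distance from $s$ to $t$ under the nonnegative weights $e\mapsto(M_e)_g$. The
Bellman--Ford algorithm checks this or finds a violated constraint, so the
ellipsoid method~\cite{GLS88} solves the program in polynomial time. To sample a
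route, start at $(s,0)$ and repeatedly choose an outgoing arc with probability
proportional to its flow.

\appendix

\section{Arbitrary Capacities}\label{app:capacities}

Bounded capacities were used only to bound the number of levels. We can avoid
the assumption by skipping the levels at which the hub distribution changes
little.

\begin{theorem}
Theorem~\ref{thm:main} holds for arbitrary positive capacities.
\end{theorem}

\begin{proof}
By Section~\ref{sec:together}, it suffices to prove Lemma~\ref{lem:main} with
the hop bound $h\cdot O(\log^2 n)$ for every $\Lambda$. The distances $d_j$ do
not increase with $j$. So the integer $m_j(v)=\lfloor\log_2Z_j(v)\rfloor$ does
not decrease with $j$, and it lies between $0$ and $\log_2n$.

Modify Algorithm~\ref{alg:route} as follows. For $0<j<k$, draw a new hub $a_j$
only if $m_j(s)>m_{j-1}(s)$, and otherwise set $a_j=a_{j-1}$. Treat $b_j$ in the
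same way, using $m_j(t)$. The hub $a_k=b_k$ is always newly drawn. Since
$\link(a,a)$ is the empty path, each side now has at most $1+\log_2n$ nonempty
links. This gives the hop bound.

Suppose that the node $a$ held at level $j$ on side $v$ was drawn at an earlier
level $i<j$. Then $d_j(v,a)\le d_i(v,a)\le\ln n$. Moreover $m_i(v)=m_j(v)$, so
$Z_j(v)\le2Z_i(v)$ and
\[
  \Pr[a=u]\le2p_i^v(u)\le4p_j^v(u)\qquad\text{for all }u.
\]
Hence Lemma~\ref{lem:smooth} holds for $a$ at level $j$ with $2\kappa$ in place
of $\kappa$. A link that ends at a newly drawn hub has independent endpoints, so
it satisfies \eqref{eq:close} with the new constant. Every other link is empty
and satisfies \eqref{eq:close} trivially. The rest of
Section~\ref{sec:charging} applies unchanged.
\end{proof}

\end{document}
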